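\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Local collapsing of the generalized Ricci flow in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Perelman's no local collapsing theorem is false for the generalized Ricci flow in every dimension $n\geq 6$. We construct a solution on $S^2\times S^2\times S^2$, with exact torsion, which is locally collapsing at a finite time. It has the product of the Riemannian Schwarzschild metric and a plane as a singularity model. The solution stays close to a noncompact family of shrinking solitons and drifts slowly to the collapsed end of that family.
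\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a closed manifold. A family of Riemannian metrics $g_t$ and closed 3-forms $H_t$ solves the generalized Ricci flow if
\begin{align}\label{GRF}
\partial_t g=-2\Rc+\tfrac12H^2,\qquad \partial_tH=-dd^*H,\qquad\text{where } H^2_{ij}=H_{ikl}H_j{}^{kl}.
\end{align}
This system is the one-loop renormalization group flow of the nonlinear sigma model \cite{OSW}. It contains the pluriclosed flow up to diffeomorphisms \cite{ST}, and it is the Ricci flow when $H=0$.

A solution on $[0,T)$ with $T<\infty$ is \emph{locally collapsing at $T$} if there are times $t_i\to T$ and $g_{t_i}$-balls $B_i$ of bounded radii $r_i$ such that
\begin{align*}
|\Rm|\leq r_i^{-2}\ \text{ on } B_i,\qquad r_i^{-n}\Vol(B_i)\to0 .
\end{align*}
Perelman \cite{Pe} proved that this never happens for the Ricci flow, and the analysis of its singularities rests on this fact.

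Part of Perelman's theory extends to \eqref{GRF}. The steady entropy is monotone by Oliynyk, Suneeta and Woolgar \cite{OSW}, and the expanding entropy by Streets \cite{S1}. However, the derivative of the shrinking entropy contains a term $-\frac16|H|^2$ of the wrong sign, so it yields noncollapsing only under a hypothesis on the torsion \cite[Chapter 6]{GRF}. Streets \cite{S2} restored monotonicity by means of an auxiliary function which accumulates $|H|^2$, and pointed out that geometric applications need more information about $H$; see also \cite{Li}. To our knowledge, it has remained open whether Perelman's theorem holds for \eqref{GRF} without any such hypothesis. Our main result shows that it does not.

\begin{theorem}\label{MT}
There is a smooth solution of \eqref{GRF} on $M=S^2\times S^2\times S^2$, defined on a finite interval $[0,T)$ and with $H_t$ exact, such that the following holds for $t$ close to $T$. Write $L=|\log(T-t)|$.
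\begin{enumerate}
\item There are a point $x\in M$ and radii $r=r(t)$ with $r^2\asymp (T-t)L^{-1/3}$ such that
\begin{align*}
|\Rm|+|\nabla H|+|H|^2\leq r^{-2}\ \text{ on } B_t(x,r)\times[t-r^2,t],\qquad \frac{\Vol_t B_t(x,r)}{r^6}\leq CL^{-1/3}.
\end{align*}
\item We have $\max_M|\Rm|\asymp L/(T-t)$.
\item There are a point $x'\in M$ and scales $\rho(t)\asymp(T-t)/L$ such that $(M,\rho^{-1}g_t,x')$ converges as $t\to T$, in the pointed Cheeger--Gromov sense, to the product of the Riemannian Schwarzschild metric and $\mathbb R^2$.
\end{enumerate}
\end{theorem}

The limit in (3) is Ricci-flat with volume growth of order five in dimension six, so it cannot model a finite time singularity of a closed Ricci flow. Taking products with flat tori in (1), we obtain the following.

\begin{corollary}
For every $n\geq6$, there is a generalized Ricci flow on a closed $n$-manifold which is locally collapsing at a finite time.
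\end{corollary}

We do not settle the question in dimensions $3$, $4$ and $5$.

Our argument has a parallel in the stability theory of Lee \cite{Lee}. When the infinitesimal solitonic deformations of a linearly stable steady soliton are integrable, he shows that the second variation is coercive transversally to the manifold of solitons. The flow is then held near that manifold and converges to one of its points. In the Hermitian case, he also uses the complex structure to treat variations of the metric and of the 2-form as one object.

We use a version of this last idea, in a setting where we obtain divergence instead of convergence. There is a curve of shrinking solitons on $S^2\times S^2$ which, at one end, looks like a Bismut-flat $S^3\times S^1$ with a short circle. We combine the metric and the 2-form into one complex function and derive from it a pair $U$ of gauge invariant quantities that vanish on this curve. The linearized operator acting on $U$ is coercive, with uniform constants up to the collapsed end, on the complement of one unstable direction. We then twist the circle over a third sphere. This produces a small force along the curve of solitons which points to the collapsed end.

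The unstable direction corresponds to the negative mode of the Schwarzschild metric found by Gross, Perry and Yaffe \cite{GPY}. We remove it, together with the size of the third sphere, by Wa\.zewski's topological method, which was used for the Ricci flow in \cite{AIK}. The solitons themselves come from Einstein--Weyl geometry, see Remark \ref{EW}.

The paper is organized as follows. In section 2, we reduce the flow to one space dimension and describe the solitons. In section 3, we derive exact evolution equations. In section 4, we prove the coercivity estimate. In section 5, we study the flow near the family of solitons. In section 6, we prove Theorem \ref{MT}.

\section{Preliminary}

\subsection{Notation and standard facts}
The letters $c,C$ denote positive universal constants, and $A\asymp B$ means $cB\leq A\leq CB$. We write $\Box=\partial_t-\Delta_{g_t}$. We use the following facts.

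\begin{itemize}
\item On a closed manifold, \eqref{GRF} has a unique maximal solution, which depends continuously on the initial data. A bound on $|\Rm|+|\nabla H|+|H|^2$ gives bounds on all derivatives after a definite time, and the solution extends as long as this quantity is bounded \cite[Chapter 5]{GRF}.
\item Suppose that on the time interval $[t-1,t]$ we have $|\Rm|+|\partial_tg|\leq C$ and unit balls have volume at least $c$. If $f\geq0$ and $\Box f\leq Cf$, then Moser's inequality \cite[Chapter 25]{Ch} gives
\begin{align}\label{Moser}
f(x,t)\leq C'\int_{t-1}^t\int_{B_t(x,1)}f\,dV\,dt' .
\end{align}
\end{itemize}

\subsection{Invariant pairs}
Let $g_1,g_2$ be the unit round metrics on two copies of $S^2$, with area forms $\omega_1,\omega_2$. We regard $SO(3)$ as the unit tangent bundle of the second sphere. Its connection form $\eta$ has fibre period $2\pi$ and satisfies $d\eta=\omega_2$. Collapsing the fibres at both ends of $[-1,1]\times SO(3)$ gives the sphere bundle of the trivial bundle $TS^2\oplus\mathbb R$. Its product with the first sphere is our manifold $M$.

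An \emph{invariant pair} is a smooth pair on $M$ of the form
\begin{align}\label{ansatz}
g=ds^2+\ell^2\eta^2+y\,g_1+v\,g_2,\qquad H=d\beta\wedge\omega_1 .
\end{align}
Here $s\in[-s_0,s_0]$ is arclength, $\ell,y,v$ are even functions of $s$, and $\beta$ is odd. At the two \emph{bolts} $s=\pm s_0$, we have $\ell=0$ and $\ell_s=\mp1$. A subscript $o$ denotes the value at $s=0$.

The metrics $g$ and the forms $\beta\omega_1$ are exactly those fixed by the following symmetries: the group $SO(3)\times SO(3)$, the right action of $O(2)$ on $SO(3)$, and the reflection of the interval composed with the antipodal map of the first sphere. By uniqueness, \eqref{GRF} preserves invariant pairs. We set
\begin{gather*}
a=\frac{\ell_s}{\ell},\qquad b=\frac{y_s}{y},\qquad \gamma=\frac{v_s}{v},\qquad h=\frac{\beta_s}{y},\qquad k=\frac2y,\qquad \tau=\frac{\ell^2}{2v^2},\\
G=\tfrac12(b^2+h^2),\qquad P=a^2+G+\tfrac12\gamma^2 .
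\end{gather*}
On functions of $s$, we have $\Delta=\partial_s^2+(a+b+\gamma)\partial_s$. By the standard cohomogeneity one formulas, the eigenvalues of $\Rc-\frac14H^2$ on the four summands of \eqref{ansatz} are
\begin{align}\label{S}
\begin{aligned}
S_0&=-(a+b+\gamma)_s-P, & S_\eta&=-\Delta\log\ell+\tau,\\
2S_1&=-\Delta\log y+k-h^2,\qquad & 2S_2&=-\Delta\log v+2/v-2\tau .
\end{aligned}
\end{align}
Moreover, $-d^*H=(\Delta\beta-2b\beta_s)\omega_1$. Thus, with $\partial_t$ taken at a fixed point of $M$, the flow is $\partial_t(ds)=-S_0\,ds$ together with
\begin{align}\label{flow}
\Box\log\ell=-\tau,\qquad \Box\log y=h^2-k,\qquad \Box\log v=2\tau-2/v,\qquad \Box\beta=-2b\beta_s .
\end{align}
The expression for $S_0$ gives the commutator formula
\begin{align}\label{comm}
\Box(f_s)=(\Box f)_s-Pf_s .
\end{align}

If $f$ is a smooth invariant function, then $af_s=f_{ss}$ at a bolt. Hence the maximum principle holds on all of $M$ for an operator $\Box-(\alpha a+f_0)\partial_s$, whenever $\alpha\geq0$ is a constant and $f_0$ is bounded.

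\subsection{A family of shrinking solitons}
Let $V(\vartheta)$ be a smooth even function which is positive on $(-\vartheta_0,\vartheta_0)$ and has a simple zero at $\vartheta_0<\pi/2$. Then the functions
\begin{align}\label{model}
ds^2=\frac{d\vartheta^2}{V},\qquad \ell^2=4q_0^2V,\qquad y=\cos^2\vartheta,\qquad \beta=\vartheta+\sin\vartheta\cos\vartheta,\qquad q_0=\frac1{|V'(\vartheta_0)|}
\end{align}
close up smoothly at the bolts. For the next proposition only, we drop the second sphere and replace $\eta$ by the angle form of a circle. This gives a pair on $S^2\times S^2$.

\begin{proposition}\label{soliton}
For $\mu_0\in(0,1)$, let $V=1-\mu_0(1+\vartheta\tan\vartheta)$. Then $(1-2\mu_0t)(g,H)$ solves \eqref{GRF} on $S^2\times S^2$.
\end{proposition}

\begin{proof}
We use \eqref{S} with $\gamma=\tau=0$. Here $\Delta f=\sec^2\vartheta\,(V\cos^2\vartheta\, f')'$, $b=-2\sqrt V\tan\vartheta$, $h=2\sqrt V$ and $V'\cos^2\vartheta=-\mu_0\beta$. Therefore $S_\eta=\mu_0$, and
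\begin{align*}
S_1=(1-V)\sec^2\vartheta+V'\tan\vartheta=\mu_0,\qquad S_0-S_\eta=ab-b_s-G=0 .
\end{align*}
Finally, $\Delta\beta-2b\beta_s=V'\beta'=-2\mu_0\beta$.
\end{proof}

As $\mu_0\to0$, we have $q_0\sim\frac\pi2\mu_0$. Away from the bolts, the soliton then looks like the Bismut-flat unit sphere $S^3$ times a circle of length $4\pi q_0$.

\begin{remark}\label{EW}
The metrics in Proposition \ref{soliton} are not new. They are Gauduchon metrics of cohomogeneity one Einstein--Weyl structures, of the kind constructed in \cite{PS,MPPS}. The relation between such structures and skew torsion in dimension four is discussed by Ferreira \cite{Fe}. Li and Ye \cite{LY} state that compact gradient shrinking solitons have $H=0$. By the computation above, that statement does not hold if soliton means self-similar solution of \eqref{GRF}. The proof of Theorem \ref{MT} does not depend on any of these references.
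\end{remark}

\section{Evolution Equations}

Let $z=y+i\beta$, and assume that the smooth function $z_s/\ell$ has no zero. We define
\begin{align*}
w=p+iq=-\frac{\ell}{z_s},\qquad Z=-\frac{z_s}{y}=-(b+ih),\qquad j=\frac{\ell}{2y},\qquad N=y|w|^2,\qquad V=\frac Gk .
\end{align*}
The deviation from the solitons is measured by the smooth functions
\begin{align*}
E=\frac{w_s}{j}-1,\qquad J=GE,\qquad F=kE,\qquad K=k-G+\frac{2\ell_{ss}}{\ell},\qquad \Psi=\frac{v_s}{\ell}.
\end{align*}
We also write $E=E_1+iE_2$ and $\sigma=\frac12\gamma^2-\tau=-\tau(1-\Psi^2)$. For the data \eqref{model}, the two meanings of $V$ agree, and
\begin{align}\label{modelK}
w=q_0(\tan\vartheta+i),\qquad N=q_0^2,\qquad E=0,\qquad K=V''+2(1-V)\sec^2\vartheta .
\end{align}
Thus $E=K=0$ on the solitons, and the scale invariant quantity $q$ is the parameter of the family.

The definitions give
\begin{align}\label{alg}
wZ=2j,\qquad |Z|^2=2G,\qquad k=\frac{2|w|^2}{N},\qquad \ell^2=4NV,\qquad b=-\frac{\ell p}{N},\qquad Gq=jh .
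\end{align}
From $w_s/w=\frac12Z(1+E)$ and $bZ+G=-\frac12Z^2$, we get
\begin{align}\label{first}
Z_s=aZ+G-\tfrac12EZ^2,\qquad \frac{G_s}{G}=2a+\re\big(Z(1-E)\big),\qquad \frac{N_s}{N}=\re(ZE).
\end{align}

\begin{proposition}\label{evol}
Along the flow, we have
\begin{align}
\Box q&=(2a+2bE_1-hE_2)q_s+(GE_1^2+\sigma)q,\label{eq}\\
\Box K&=(2k-4G-K)K-2G\re J+|J|^2+\Sigma,\label{eK}\\
\Box J&=-2i\im(ZE)J_s-(G+2ab+4a^2-\Theta)J-GK+\bar Z\sigma_s,\label{eJ}\\
\Box F&=(4a-2ZE)F_s-k(F+K)+\big(K-E(Z_s+(a+b)Z)\big)F+2k\sigma_s/Z,\label{eF}\\
\Box\Psi&=2(a-\gamma)\Psi_s-G\Psi+(1-\Psi^2)(2\ell_s/v-\tau\Psi),\label{ePsi}
\end{align}
where
\begin{align*}
\Sigma&=\gamma^2(k-K)-2a\gamma\gamma_s-2\tau_{ss}-4a\tau_s,\\
\Theta&=K-\gamma^2+2\re J-G|E|^2+2a\re(ZE)+2i\im(ZE)G_s/G-E(Z_s+(a-b)Z).
\end{align*}
\end{proposition}

\begin{proof}
We repeatedly use \eqref{comm} and the identity $\Box f/f=\Box\log f-(f_s/f)^2$.

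By \eqref{flow}, we have $\Box z=-2-z_s^2/y$. Put $\theta=z_{ss}/z_s=a-\frac12Z(1+E)$. Then $\Box\log z_s=2Z\theta-bZ-P+\theta^2$, and hence
\begin{align*}
\Box w/w=\sigma+2\theta(a-\theta-Z)+bZ+G=\sigma+aZ(E-1)-\tfrac12Z^2E^2 .
\end{align*}
In other words,
\begin{align}\label{ew}
\Box w=\sigma w+j\big(2a(E-1)-ZE^2\big).
\end{align}
Since $q_s=jE_2$ and $jh=Gq$, the imaginary part of \eqref{ew} is \eqref{eq}.

Next, we have $j_s=(a-b)j$, $\Box\log j=k-h^2-\tau$ and $2(a_s+a^2)=K-k+G$. We differentiate \eqref{ew} and substitute $w_s=j(1+E)$ to get
\begin{align}\label{eE}
\begin{aligned}
\Box E={}&(4a-2b-2ZE)E_s+2(G-k-2ab)E+K(E-1)\\
&-E^2\big(Z_s+(a-b)Z\big)+2\sigma_s/Z .
\end{aligned}
\end{align}
Put $Y=Z(1-E)$. From $G=2j^2/|w|^2$ and \eqref{ew}, we find
\begin{align*}
\Box\log G=2k-2h^2-\gamma^2+2a\re Y+\re\big(\tfrac12Y^2-Z^2\big).
\end{align*}
We subtract $(G_s/G)^2=(2a+\re Y)^2$ and use $(\re Y)^2=G|1-E|^2+\frac12\re (Y^2)$. Together with \eqref{flow}, this gives
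\begin{align}\label{eG}
\Box G=-2aG_s+G\big(2k-2G-\gamma^2-G|1-E|^2\big),\qquad \Box k=k(k-2G).
\end{align}
Equations \eqref{eJ} and \eqref{eF} follow from \eqref{eE}, \eqref{eG} and the product rule.

Let $m=\ell_{ss}/\ell=a_s+a^2$. We have $\Box a=-\tau_s-Pa$ and $\Box a_s=-\tau_{ss}-aP_s-2Pa_s$, so
\begin{align*}
\Box m=-2m^2-(2G+\gamma^2)m-aG_s-a\gamma\gamma_s-\tau_{ss}-2a\tau_s .
\end{align*}
Combining this with \eqref{eG}, we obtain
\begin{align*}
\Box K=(k-2G)^2-(2m+G)^2-2G\re J+|J|^2+\Sigma .
\end{align*}
This is \eqref{eK}, because $2m+G=K-(k-2G)$. Finally, \eqref{ePsi} follows by differentiating $\Box v=-2+\ell^2(1-\Psi^2)/v$ and using $\Box\ell=-(\tau+a^2)\ell$.
\end{proof}

Equation \eqref{eq} explains the construction. The twisting term $\sigma\leq0$ decreases $q$, and the only term opposing it is quadratic in the deviation from the solitons.

\section{Coercivity near the Collapsed End}

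\subsection{Admissible pairs}
For an invariant pair, we define
\begin{align*}
\rho=\frac{\ell_o^2}{4},\qquad \e=\sqrt{\frac{\rho}{y_o}},\qquad \mu=\frac{2\e^3}{\pi\rho}.
\end{align*}
\emph{All estimates in sections 4 and 5 are stated after the constant parabolic rescaling which makes $\rho=1$ at the time under consideration.} We write $A\simeq B$ for $A=(1+O(\e))B$, and $o(1)$ for a quantity which tends to zero uniformly with $\e$. The number $\e_*>0$ is a small universal constant, chosen after all the other constants.

\begin{defn}\label{adm}
An invariant pair is \emph{admissible} if $\e\leq\e_*$, the function $w$ is defined, and
\begin{gather}
\tfrac12\leq N\leq2,\qquad \tfrac12\e\leq q\leq2\e,\qquad |w|\leq2,\qquad |\ell_s|\leq2|w|^2,\label{A1}\\
|F|+|K|\leq\e^{4.2},\qquad |\Psi|+|\Psi_s|\leq\e^2,\label{A2}\\
\tfrac12\leq\mu v_o\leq\tfrac32.\label{A3}
\end{gather}
\end{defn}

For such a pair, $k\asymp|w|^2\geq\e^2/4$, so $|E|\leq\e^4|w|^{-2}\leq4\e^2$. As $p_s=j(1+E_1)$, the function $p$ increases from $0$ to some $p_0\leq2$ on the half $s\geq0$. We use $\zeta=p/p_0\in[0,1]$ as a coordinate there.

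\begin{lemma}\label{geom}
An admissible pair satisfies the following on $s\geq0$.
\begin{enumerate}
\item $N\simeq1$, $q\simeq\e$, $p\simeq\zeta$, $V\simeq1-\zeta$ and $v\simeq v_o$.
\item $|\ell_s|\leq(1+O(\e))|w|^2$ everywhere, and $-\ell_s\simeq|w|^2$ for $\zeta\geq\sqrt\e$.
\item $G+2ab-k=-2\mu+O(\e^2|w|^2)$.
\end{enumerate}
In particular, the inequalities \eqref{A1} are strict.
\end{lemma}

\begin{proof}
By \eqref{alg} and \eqref{first}, the $p$-derivatives of $q$, $N$ and $v$ are $O(\e^4|w|^{-2})$, $O(\e^4|w|^{-3})$ and $O(\e^2|w|^{-2})$. Hence
\begin{align*}
q=q_o+O(\e^3),\qquad N=N_o+O(\e^2),\qquad v=v_o+O(\e).
\end{align*}
Put $R^2=p^2+q_o^2=(1+O(\e^2))|w|^2$, $u=1-\ell^2/4N_o$ and $\chi=-\ell_s$. Then
\begin{align*}
\frac{du}{dp}=(1+O(\e^2))\frac{\chi}{R^2},\qquad \frac{d\chi}{dp}=\frac{2(1-V-K/k)}{1+E_1}=2u+O(\e^2).
\end{align*}
In the last step we used that $u$ is bounded, by the first equation and \eqref{A1}. The function $I=R^2u-p\chi$ satisfies $dI/dp=O(\e^2R)$, so $I=I_o+O(\e^2R^2)$. Moreover, $d(\chi/R^2)/dp=2IR^{-4}+O(\e^2R^{-2})$ and $\chi_o=0$. Therefore
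\begin{align}\label{chi}
\frac{\chi}{R^2}=I_o\int_0^p\frac{2\,dp}{R^4}+O(\e),\qquad\text{where } 0\leq\frac{\pi}{2q_o^3}-\int_0^p\frac{2\,dp}{R^4}\leq\frac1{p^3}.
\end{align}

At the bolt we have $u=\chi=1$, so $p_0\geq\frac12$ by \eqref{A1}. Now \eqref{chi} gives $I_o=O(\e^3)$. Thus $p_0^2+q_o^2-p_0=I(p_0)=O(\e^2)$, and $p_0=1+O(\e^2)$. Using \eqref{chi} at the bolt again, we get $I_o\simeq\frac2\pi q_o^3$, which proves (2). Since $I_o=q_o^2(1-1/N_o)$ and $q_o^2=\e^2N_o$, we also get $N_o\simeq1$ and $q_o\simeq\e$.

For $\zeta\leq\frac12$, we have $u=(p\chi+I)/R^2=p+O(\e)$ by \eqref{chi}. For $\zeta\geq\frac12$, we have $du/dp\simeq1$ and $u(p_0)=1$. In both cases $V\simeq1-u\simeq1-\zeta$. Finally, by \eqref{alg},
\begin{align*}
G+2ab-k=-\frac2N\big(|w|^2(1-V)-p\chi\big)=-\frac2N\big(I+O(\e^2R^2)\big),
\end{align*}
which gives (3).
\end{proof}

We record the consequences for the terms in Proposition \ref{evol}. Since $v\asymp\e^{-3}$, $\gamma=\ell\Psi/v$ and $2\ell_{ss}/\ell=K-k(1-V)$, we have
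\begin{gather}
|\gamma|\leq C\e^5\ell,\qquad |a\gamma|+|\gamma_s|\leq C\e^5,\qquad -\sigma\asymp\tau\asymp\e^6V,\qquad |\ell_{ss}/\ell|\leq C|w|^3,\label{B1}\\
|Z|\asymp\ell|w|,\qquad |aZ|+|Z_s|+|G_s|\leq C|w|^2,\qquad |ZE|\leq C\e^3.\label{B2}
\end{gather}
From $\tau_s=\ell\ell_s/v^2-2\tau\gamma$, we get $|\sigma_s|\leq C\e^6\ell|w|^2$ and $|\tau_{ss}|+|a\tau_s|\leq C\e^6|w|^3$. Hence
\begin{align}\label{B3}
|\Theta|\leq C\e^4,\qquad |\Sigma|+|Z\sigma_s|+k|\sigma_s/Z|\leq C\e^6|w|^3 .
\end{align}
By \eqref{S} and \eqref{first}, each of $S_0,S_\eta,S_1$ equals $-\frac12(G+2ab-k)$ plus a linear combination of $K$, $\re(EZ^2)$, $a\gamma$, $b\gamma$, $\gamma^2$, $\gamma_s$ and $\tau$. Therefore
\begin{align}\label{B4}
S_0,\ S_\eta,\ S_1=\mu+O(\e^2|w|^2),\qquad S_2=1/v_o+O(\e^4).
\end{align}
In particular, along a flow of admissible pairs,
\begin{align}\label{B5}
\partial_t\log\rho=-2\mu+O(\e^4),\qquad \partial_t\log\e=O(\e^4),\qquad \partial_tv_o=-2+O(\e).
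\end{align}

The components of $\Rm$ are linear combinations of $\ell_{ss}/\ell$, $k$, $b_s$, $b^2$, $ab$, $\gamma_s$, $\gamma^2$, $a\gamma$, $b\gamma$, $1/v$, $\tau$ and $(\ell/v)_s$. Those of $\nabla H$ are linear combinations of $h_s$, $ah$, $bh$, $\gamma h$ and $h\ell/v$. Thus
\begin{align}\label{B6}
|\Rm|+|\nabla H|+|H|^2\leq C|w|^2 .
\end{align}
Lemma \ref{geom} also gives $\ell\asymp\min(1,s_0-|s|)$. Since $y,v\geq c$ and $|b|+|\gamma|\leq C$, every unit ball has volume at least $c$.

\subsection{The stability form}
We integrate even functions over $[0,s_0]$ against
\begin{align*}
d\nu=\frac{\ell yv}{2\rho^2v_o}\,ds,
\end{align*}
which is a scale invariant multiple of the Riemannian measure. For a pair $U=(K,J)$ we put $|U|^2=K^2+2|J|^2$, and we denote the real $L^2(d\nu)$ product and norm by $(\cdot,\cdot)$ and $\|\cdot\|$. In this subsection, $K$ is an arbitrary smooth real function and $J$ is an arbitrary smooth complex function vanishing at the bolt. Define
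\begin{align*}
Q_+(U)&=\int\Big(|U_s|^2+2k|J+VK|^2+8a^2|J|^2+2\mu K^2\Big)d\nu,\\
Q(U)&=Q_+(U)-\int2k(1-V)^2K^2\,d\nu .
\end{align*}
Let $\psi$ be the positive multiple of $(k^2,0)$ with $\|\psi\|=1$.

\begin{lemma}\label{elem}
If $f$ is a function on $[0,1]$ with mean zero, then
\begin{align*}
\int_0^1xf'^2\,dx+3f(1)^2\geq\frac{30}{7}\int_0^1f^2\,dx .
\end{align*}
\end{lemma}

\begin{proof}
Let $f_1=\sqrt3\int(2x-1)f=\sqrt3\int x(1-x)f'$. The Legendre operator has eigenvalues $0,2,6,\dots$, so
\begin{align*}
\int x(1-x)f'^2\geq6\int f^2-4f_1^2 .
\end{align*}
The first two Legendre coefficients of $xf'$ are $f(1)$ and $\sqrt3f(1)-2f_1$. Hence
\begin{align*}
\int x^2f'^2+3f(1)^2\geq4f(1)^2+\big(\sqrt3f(1)-2f_1\big)^2\geq\frac{16}7f_1^2 .
\end{align*}
We add the two inequalities and use $f_1^2\leq\int f^2$.
\end{proof}

\begin{proposition}\label{coer}
For an admissible pair, the following hold.
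\begin{enumerate}
\item $\int(|w|^4+\e^3)|U|^2d\nu\leq CQ_+(U)$ and $\int|w|^3|U|\,d\nu\leq C|\log\e|\,Q_+(U)^{1/2}$.
\item $|Q(U)|+(U,\psi)^2\leq CQ_+(U)$ and $Q_+(\psi)\leq C$.
\item $Q(\psi)=-\frac57+o(1)$.
\item If $(U,\psi)=0$, then $Q(U)\geq\frac1{20}Q_+(U)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{geom} and \eqref{alg}, we have $|w|^2\simeq\zeta^2+\e^2$ and
\begin{gather*}
d\nu\simeq\frac{d\zeta}{|w|^4},\qquad |U_s|^2d\nu\simeq(1-\zeta)|U_\zeta|^2d\zeta,\\
2k\,d\nu\simeq\frac{4\,d\zeta}{\zeta^2+\e^2},\qquad 2\mu\,d\nu\simeq\frac{4\e^3\,d\zeta}{\pi(\zeta^2+\e^2)^2}.
\end{gather*}
Moreover, $2k(1-V)^2d\nu\leq C\,d\zeta$ everywhere. For $\zeta\geq\sqrt\e$, we have
\begin{align*}
8a^2d\nu\simeq\frac{2\,d\zeta}{1-\zeta},\qquad 2k(1-V)^2d\nu=(4+o(1))\,d\zeta .
\end{align*}

We regard $U$ as a function of $\zeta$ and normalize $Q_+(U)=1$. By Cauchy--Schwarz,
\begin{align}\label{osc}
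|U(\zeta)-U(0)|^2\leq C|\log(1-\zeta)| .
\end{align}
So $U=U(0)+o(1)$ on $[0,\sqrt\e]$. The measure $2\mu\,d\nu$ gives this interval mass $1+o(1)$. Therefore $K(0)=O(1)$ and
\begin{align}\label{rob1}
\int2\mu K^2d\nu\geq K(0)^2-o(1).
\end{align}
The measure $2k\,d\nu$ gives the same interval mass at least $c/\e$, which forces $J(0)=-K(0)+o(1)$. Now (1) follows from \eqref{osc}. Since $\psi=(\sqrt5+o(1))(|w|^4,0)$, so does the first part of (2).

By \eqref{alg}, we have $(k^2)_s=2\ell pk^2/N$. Hence $Q_+(\psi)\leq C$, and
\begin{align*}
\tfrac15Q(\psi)=\int_0^1\Big(16(1-\zeta)\zeta^6+4(1-\zeta)^2\zeta^6-4\zeta^8\Big)d\zeta+o(1)=-\tfrac17+o(1).
\end{align*}

To prove (4), we use $J(1)=0$ to get
\begin{align*}
\int_{\sqrt\e}^1\Big(2(1-\zeta)|J_\zeta|^2+\frac{2|J|^2}{1-\zeta}\Big)d\zeta\geq\int_{\sqrt\e}^14|J||J_\zeta|\,d\zeta\geq2|J(\sqrt\e)|^2=2K(0)^2+o(1).
\end{align*}
Together with \eqref{rob1}, this gives
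\begin{align*}
\int_0^1(1-\zeta)K_\zeta^2\,d\zeta+3K(0)^2\leq1+o(1).
\end{align*}
If $(U,\psi)=0$, then $\int K\,d\zeta=o(1)$. We apply Lemma \ref{elem}, with $x=1-\zeta$, to $K$ minus its mean. It yields $\int K^2d\zeta\leq\frac7{30}+o(1)$. Therefore $Q(U)\geq1-\frac{28}{30}-o(1)\geq\frac1{20}$.
\end{proof}

\section{The Flow near the Family of Solitons}

From now on, $K$ and $J$ are again the functions of section 3. We define the scale invariant quantities
\begin{gather*}
U=\rho(K,J),\qquad A=(U,\psi),\qquad U^\perp=U-A\psi,\\
X_1=\frac{A}{\sqrt{\|U^\perp\|^2+\e^{8.8}}},\qquad X_2=2(\mu v_o-1).
\end{gather*}
Note that \eqref{A3} says $|X_2|\leq1$. We call a solution \emph{trapped} on an interval if it is admissible and satisfies $|X_1|\leq1$ there. Throughout this section, we consider a solution which is trapped on $[0,t_1]$ and satisfies
\begin{align}\label{init}
E=0,\qquad \Psi=0,\qquad U^\perp=0,\qquad \e\leq\e_*/4\qquad\text{at } t=0 .
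\end{align}

\subsection{The energy estimate}

\begin{proposition}\label{energy}
We have $\|U\|\leq C\e^{4.4}$ on $[0,t_1]$. If $|X_i|=1$ at some time, for $i=1$ or $i=2$, then $\frac{d}{dt}|X_i|>0$ at that time.
\end{proposition}

\begin{proof}
By \eqref{eK}, \eqref{eJ}, Lemma \ref{geom}(3) and \eqref{B2}--\eqref{B5},
\begin{align*}
\partial_tU=\Big(\Delta K+(2k-4G-2\mu)K-2G\re J,\ \ \Delta J-(k+4a^2)J-GK\Big)+\mathcal R,
\end{align*}
where $|\mathcal R|\leq C(\e^2|w|^2|U|+\e^3|U_s|+\e^6|w|^3)$. Since $G=kV$, the operator in parentheses is symmetric and its quadratic form is $-Q$. There is no boundary term at $s=0$, by the reflection symmetry.

By \eqref{B4} and \eqref{B5}, we have $\partial_t(d\nu)=O(\e^2|w|^2)d\nu$ and $\partial_t\psi=O(\e^2)\psi$. Note also that $\e^2|w|^2\leq\e^{1/2}(|w|^4+\e^3)$. Hence parts (1) and (2) of Proposition \ref{coer} give
\begin{align*}
\tfrac12\tfrac{d}{dt}\|U\|^2=-Q(U)+O(\mathcal E),\qquad \tfrac12\tfrac{d}{dt}A^2=-A\,Q(U,\psi)+O(\mathcal E),
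\end{align*}
with $\mathcal E=\e^{1/2}Q_+(U)+\e^6|\log\e|\,Q_+(U)^{1/2}$.

Let $\mathcal D=\|U\|^2-2A^2=\|U^\perp\|^2-A^2$. The mixed terms cancel in its derivative, and Proposition \ref{coer} gives
\begin{align}\label{D}
\tfrac{d}{dt}\mathcal D=-2Q(U^\perp)+2A^2Q(\psi)+O(\mathcal E)\leq-c\,Q_+(U)+\e^{11.9}.
\end{align}
We also have $\frac{d}{dt}\|U\|^2\leq CQ_+(U)+\e^{11.9}$. For a large universal constant $C_1$, the function $\mathcal B=\|U\|^2+C_1\mathcal D$ therefore satisfies
\begin{align*}
\tfrac{d}{dt}\mathcal B\leq-Q_+(U)+C\e^{11.9}\leq-c\,\e^3\mathcal B+C\e^{11.9}.
\end{align*}
Here we used $\mathcal B\leq(1+C_1)\|U\|^2\leq C\e^{-3}Q_+(U)$. Initially $\mathcal B\leq0$, and $\partial_t\e^{8.8}=O(\e^{12.8})$ by \eqref{B5}. So $\mathcal B$ can never reach $\e^{8.8}$. The condition $|X_1|\leq1$ says $\mathcal D\geq-\e^{8.8}$, and we conclude that $\|U\|^2\leq(1+C_1)\e^{8.8}$.

If $|X_1|=1$, then $\mathcal D+\e^{8.8}=0$ and $Q_+(U)\geq cA^2\geq c\,\e^{8.8}$. By \eqref{D}, the function $\mathcal D+\e^{8.8}$ has negative derivative, so $|X_1|$ has positive derivative. Finally, \eqref{B5} gives
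\begin{align*}
\partial_t\log(\mu v_o)=2\mu\Big(1-\frac1{\mu v_o}\Big)+O(\e^4),
\end{align*}
which proves the claim for $X_2$.
\end{proof}

\subsection{Pointwise estimates}

\begin{proposition}\label{point}
On $[0,t_1]$, we have $|F|+|K|\leq C\e^{4.4}$ and $|\Psi|+|\Psi_s|\leq C\e^3$. In particular, the inequalities \eqref{A2} are strict.
\end{proposition}

\begin{proof}
\emph{The bound on $K$.} The term $-4a^2J$ in \eqref{eJ} has a good sign and the other coefficients are bounded, so $\Box|U|^2\leq C(|U|^2+\e^{12})$. Fix a time $t$ and rescale so that $\rho(t)=1$. By \eqref{B4} and \eqref{B5}, the metric, $\rho$ and $\e$ change by factors $1+o(1)$ in a unit of time.

Suppose first that $t\leq1$. We have $|U|=|A||\psi|\leq C\e^{4.4}$ at time $0$, and the maximum principle gives the same bound at time $t$. If $t>1$, we apply \eqref{Moser} to $|U|^2+\e(t)^{12}$. A unit ball meets each level set of $s$ in a set of volume at most $C\ell y$, so the integral of $|U|^2$ over the ball is at most $C\|U\|^2$. In both cases, $|K|\leq C\e^{4.4}$.

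\emph{The bound on $F$.} By \eqref{eF}, \eqref{B2} and \eqref{B3},
\begin{align*}
(\Box-4a\partial_s)|F|^2&\leq-2|F_s|^2+C\e^3|F||F_s|-(2k-C\e^4)|F|^2+Ck\e^{4.4}|F|\\
&\leq-k|F|^2+Ck\e^{8.8}.
\end{align*}
The factor $\rho^2\e^{-8.8}$ has logarithmic derivative $O(\e^3)$, which is less than $k/2$. So the maximum principle bounds $\rho^2\e^{-8.8}|F|^2$ by a universal constant.

\emph{The bound on $\Psi$.} From \eqref{flow} and Lemma \ref{geom}, we have
\begin{align}\label{barrier}
(\Box-2a\partial_s)\ell^2=-8\ell_s^2-2\tau\ell^2,\qquad \ell_s^2+V\asymp1 .
\end{align}
Let $\phi=\e^3(8-\ell^2/\rho)$, so that $3\e^3\leq\phi\leq8\e^3$. For the operator $\mathcal L=\Box-2(a-\gamma)\partial_s+G$, we get
\begin{align*}
\mathcal L\phi\geq\e^3(8\ell_s^2+3G-C\e^3)\geq c\,\e^3|w|^2 .
\end{align*}
On the other hand, $|\mathcal L\Psi|\leq C\e^3|w|^2$ by \eqref{ePsi}. Since $\Psi$ vanishes initially, $|\Psi|\leq C\phi$.

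\emph{The bound on $\Psi_s$.} We differentiate \eqref{ePsi} by means of \eqref{comm}. Since $2a_s-G-P=K-k-G-3a^2-\frac12\gamma^2$, we obtain
\begin{align*}
\big(\Box-2(a-\gamma)\partial_s\big)\Psi_s=-\big(k+G+3a^2+O(\e^4)\big)\Psi_s+O(k\e^3).
\end{align*}
The function $\Psi_s$ vanishes initially and at the bolts. So the maximum principle bounds $\rho^{1/2}\e^{-3}|\Psi_s|$.
\end{proof}

\subsection{The drift along the family}

\begin{proposition}\label{drift}
On $[0,t_1]$, we have $\e(t)\leq2\e(0)<\e_*$ and
\begin{align*}
\e(t)^{-3}\asymp\e(0)^{-3}+\log\frac{\rho(0)}{\rho(t)} .
\end{align*}
\end{proposition}

\begin{proof}
Let $\mathcal L=\Box-(2a+2bE_1-hE_2)\partial_s$. By \eqref{eq},
\begin{align*}
\mathcal L\log q=\sigma+GE_1^2+(jE_2/q)^2 .
\end{align*}
The last two terms are at most $CV|F|^2\e^{-2}\leq C\e^{6.4}V$. By \eqref{B1}, it follows that $-\mathcal L\log q\asymp\e^6V$. Moreover, \eqref{barrier} gives $\mathcal L(\e^6\ell^2/\rho)=\e^6(-8\ell_s^2+O(\e^3))$. Hence
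\begin{align*}
-\mathcal Lf\asymp\e^6\qquad\text{for } f=\log q+\e^6\ell^2/\rho .
\end{align*}
By the maximum principle, $\max f$ decreases at a rate of at least $c\,\e^6$, and $\min f$ decreases at a rate of at most $C\e^6$. As $e^f\simeq\e$ everywhere, the first claim follows.

By \eqref{B5}, we have $-\partial_t\log\rho\asymp\e^3$. So, as functions of $-\log\rho$, the quantity $e^{-3\max f}$ grows at a rate of at least $c$, and $e^{-3\min f}$ grows at a rate of at most $C$. Integration gives the second claim.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{A solution which stays trapped}
Fix a small $\mu_0>0$. For $|\kappa|\leq(\frac\pi2\mu_0)^{6.4}$, we consider the data \eqref{model} with
\begin{align*}
V=1-\mu_0(1+\vartheta\tan\vartheta)-\kappa(1-\tan^2\vartheta).
\end{align*}
The first zero of $V$ is simple and satisfies $\tan\vartheta_0\sim2/(\pi\mu_0)$ as $\mu_0\to0$. Consequently $\e\sim q_0\sim\frac\pi2\mu_0$, and $\rho=\e^2$. We take $v$ to be the constant for which $X_2$ has a prescribed value $\xi\in[-1,1]$.

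By \eqref{modelK}, these pairs have $E=\Psi=0$ and $K=\kappa k^2$. Thus
\begin{align*}
U^\perp=0,\qquad |\rho K|\leq C\e^{4.4},\qquad X_1=\Big(\frac4{\sqrt5}+o(1)\Big)\kappa\,\e^{-6.4},
\end{align*}
and $X_1$ does not depend on $\xi$. The bounds \eqref{A1} follow from \eqref{modelK} and $\ell_s=q_0V'$. So the pairs are admissible and satisfy \eqref{init}. Since $4/\sqrt5>1$, there is an interval $[\kappa_-,\kappa_+]$ around $0$ on which $|X_1|\leq1$ and $X_1(\kappa_\pm)=\pm1$.

\begin{proposition}\label{trap}
For some $(\kappa,\xi)\in[\kappa_-,\kappa_+]\times[-1,1]$, the solution is trapped on its whole maximal interval $[0,T)$.
\end{proposition}

\begin{proof}
Suppose not. Being trapped is a closed condition, so each of these solutions is trapped on a maximal interval $[0,t^*]$ with $0\leq t^*<T$. By Lemma \ref{geom} and Propositions \ref{point} and \ref{drift}, the conditions \eqref{A1}, \eqref{A2} and $\e\leq\e_*$ are strict on $[0,t^*]$. Hence $X=(X_1,X_2)$ lies on the boundary of the square $[-1,1]^2$ at time $t^*$.

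By Proposition \ref{energy}, $X$ lies in the open square before $t^*$ and outside the closed square just after $t^*$. It follows that $t^*$ depends continuously on $(\kappa,\xi)$, and that it vanishes on the boundary of the parameter rectangle. Thus $(\kappa,\xi)\mapsto X(t^*)$ is a continuous map from the rectangle to the boundary of the square. Its restriction to the boundary of the rectangle has degree one, which is impossible.
\end{proof}

\subsection{The singularity}

\begin{proof}[Proof of Theorem \ref{MT}]
Take the solution of Proposition \ref{trap}. By \eqref{B5}, we have $\partial_tv_o\leq-1$, so $T<\infty$. The function $\rho$ is decreasing, and $|\Rm|+|\nabla H|+|H|^2\leq C/\rho$ by \eqref{B6}. Since $T$ is maximal, $\rho\to0$.

By Proposition \ref{drift}, we have $\e^{-3}\asymp|\log\rho|$ near $T$. Hence $v_o\asymp\rho\,\e^{-3}\to0$, and \eqref{B5} gives $v_o\asymp T-t$. We conclude that
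\begin{align}\label{rates}
\e\asymp L^{-1/3},\qquad \rho\asymp(T-t)/L,\qquad y_o=\rho\,\e^{-2}\asymp(T-t)L^{-1/3}.
\end{align}

(1) Let $x$ be a point with $s=0$, and let $r=\delta\sqrt{y_o}$ for a small universal constant $\delta$. We rescale so that $\rho(t)=1$, and then $r=\delta/\e$. Since $|w_s|\leq C|w|^2$, we have $|w|\leq3\e$ on the region $|s|\leq c/\e$. There, \eqref{B6} and \eqref{B4} give
\begin{align*}
|\Rm|+|\nabla H|+|H|^2\leq C\e^2,\qquad |\partial_tg|\leq C\e^3 .
\end{align*}
During $[t-r^2,t]$, the metric on this region, $\rho$ and $\e$ therefore change by factors $1+O(\e)$. For small $\delta$, this proves the curvature bound in (1).

The ball $B_t(x,r)$ lies in $|s|\leq r$, where $\ell\leq3$ and $y\leq Cr^2$. Its projection to $(S^2,v_og_2)$ lies in a disc of radius $2r$. Hence its volume is at most $Cr^5\leq C\e r^6$, and (1) follows from \eqref{rates}.

(2) At a bolt, the first sphere is totally geodesic with curvature $1/y\simeq1/\rho$. Together with \eqref{B6}, this gives $\max|\Rm|\asymp1/\rho$.

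(3) Let $x'$ be a point of the bolt $s=s_0$, and put $\varrho=1/\zeta$. By Lemma \ref{geom}, on any bounded range of $\varrho\geq1$, the metric $\rho^{-1}g_t$ agrees up to a factor $1+o(1)$ with
\begin{align*}
\frac{d\varrho^2}{1-1/\varrho}+4\Big(1-\frac1\varrho\Big)\eta^2+\varrho^2g_1+\frac{v_o}{\rho}\,g_2 .
\end{align*}
Since $v_o/\rho\to\infty$, the last factor converges to $\mathbb R^2$ and the connection $\eta$ becomes flat. The first three terms then form the Riemannian Schwarzschild metric. The curvature bound \eqref{B6}, the derivative estimates and the lower volume bound for unit balls show that the convergence is smooth.
\end{proof}

\begin{remark}
At the point $x$, we have $|H|^2\asymp1/y_o\asymp L^{1/3}/(T-t)$. This is not integrable in time, which is why the shrinking entropy gives no bound for this solution.
\end{remark}

\end{document}
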